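# Dynamical Cobordisms Between Arbitrary Ricci-Flat Compactifications

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct expanding solutions of the vacuum Einstein equations in which any finite or countable collection of compact Ricci-flat manifolds of a given dimension appear as the compact space in different regions of one universe. The manifolds may differ in topology and holonomy, they need not be cobordant, and their moduli can be prescribed exactly. The solutions are globally hyperbolic and future geodesically complete, and no horizon separates the regions. This proves, for all Ricci-flat compactifications, a conjecture of Hellerman and Kleban, whose explicit solutions were locally flat. In particular there is a single solution of eleven-dimensional supergravity whose late-time limits include every compactification to four dimensions on a Ricci-flat seven-manifold.

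## 1 Introduction

String theory has a great many compactifications, and they are usually studied one at a time. To treat them as a landscape one would like to know that they can occur together, in different parts of a single solution. This is hardest to arrange when the compact spaces differ in topology, since no lower-dimensional effective field theory describes the region between them.

Hellerman and Kleban [1] showed that a slow expansion helps. The Lorentzian cone over a negatively curved Einstein manifold is a vacuum solution, and each thin part of the manifold looks like a compactification. Their examples are hyperbolic, so the compact spaces are circles, tori and their flat quotients. They suggested that nearly any compactifications could be joined in this way by a more general Einstein manifold, and perhaps the entire landscape at once. They singled out Calabi–Yau manifolds of different topology as an open case.

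In this note we prove this for all Ricci-flat compactifications. As in the three-legged example of [1], the spatial slices have infinite volume.

Interpolation between vacua has since been studied through the cobordism conjecture [2] and its dynamical versions [3]. There the walls are generally defects, or singular solutions of the low-energy equations. Our solutions are smooth and have no sources.

The closest mathematical work is that of Mazzeo and Pacard [4]. They extended the combination theorems for hyperbolic manifolds [5] by joining conformally compact Einstein manifolds at points of their boundaries. We use their neck, but their theorem does not allow cusps. Einstein metrics with cusps of bounded curvature have been filled, deformed and constructed in [6, 7, 8]. Recently Chen and Sha [9] obtained Kähler–Einstein manifolds with several cusps over Ricci-flat Kähler manifolds. Their cross-sections are nontrivial circle bundles whose fiber collapses faster than the base, so they are not the product compactifications wanted here. To our knowledge, no connected Einstein manifold with two non-flat Ricci-flat cusps was previously known.

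Two difficulties must be overcome. The curvature of such a cusp is unbounded. Also, a disturbance in the interior shifts the moduli of the cross-section, and it excites its tachyons if there are any. We cancel these modes exactly by a finite-dimensional change at conformal infinity. As a result we need no assumption on the holonomy, stability or deformation theory of the compact spaces. The construction is carried out in the appendices.

## 2 Ricci-flat cusps

We start from the metric

$$ds^2=-dt^2+t^2g+ds_m^2,\qquad \mathrm{Ric}_g=-d\,g ,\tag{1}$$

where $g$ is a metric on a manifold $M$ of dimension $d+1$ and $ds_m^2$ is flat $\mathbb R^m$. This spacetime is Ricci-flat. With constant dilaton and no flux, it solves the two-derivative bulk equations of string or M-theory in the appropriate dimension.

A closed Ricci-flat $d$-manifold $(X,\gamma)$ provides one choice of $g$:

$$g_0=\frac{dx^2+\gamma}{x^2},\qquad 0<x<\infty .\tag{2}$$

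It has a conformal boundary at $x=0$ and a cusp as $x\to\infty$. Let $P=\nabla^*\nabla-2\mathring R$ be the Lichnerowicz operator of $X$ on symmetric tensors. Let $\mu^2$ be the smallest positive eigenvalue of $P$ or of the Laplacian on functions or one-forms. Thus $\mu$ is the Kaluza–Klein gap.

### 2.1 Pants with arbitrary legs

Our result is that any such cusps can be sewn together.

> **Theorem.** Let $(X_i,\gamma_i)$ be a finite or countable list of closed connected Ricci-flat manifolds of dimension $d$. Choose numbers $\nu_i>0$ and $0<\sigma_i<\mu_i$. There is a smooth, complete, connected Riemannian manifold $(M,g)$ of dimension $d+1$, with $\mathrm{Ric}_g=-d\,g$, having the following properties.
>
> **(a)** $M$ has disjoint ends $[1,\infty)\times X_i$. On the $i$-th end, the tensor $x^2g-(dx^2+\gamma_i)$ and its first two derivatives, measured with $dx^2+\gamma_i$, are bounded by $\nu_i e^{-\sigma_ix}$.
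>
> **(b)** $M$ is the interior of the boundary connected sum of the manifolds $[0,\infty)\times X_i$. For a list of length $N$ it has exactly one further end, which is conformally compact with boundary $X_1\#\cdots\#X_N$.
>
> **(c)** If every $X_i$ is flat, then $g$ is hyperbolic.
>
> **(d)** If $d\ge4$ and $P_i\ge0$ for every $i$, then the operator $L_g=\nabla^*\nabla-2\mathring R$ of $g$ satisfies $L_g\ge1$ on compactly supported symmetric tensors.

The flat case, which includes all $d\le3$, is Klein's classical combination [5]. For $d=1$ and $N=2$ it gives a pair of pants with two cusped legs. The new content is the non-flat case.

The thin regions used most in [1] are "garters", where a circle has minimal length. For $d\geq 2$ a Ricci-flat cross-section cannot be a garter. If a hypersurface in $M$ is scalar-flat and has second fundamental form $A$, the Gauss equation gives $(\mathrm{tr}A)^2-|A|^2=d(d-1)$. Since $|A|^2\ge(\mathrm{tr}A)^2/d$, it follows that $|\mathrm{tr}A|\ge d$. The cusp (2) saturates this bound, so its volume varies as slowly as the field equations allow.

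### 2.2 Cusp theory

Consider the $i$-th leg and drop the index. The local size of $X$ is $U=t/x$. Setting $V=tx$, part (a) gives

$$ds^2=-dU\,dV+U^2\gamma+ds_m^2 ,\tag{3}$$

with relative error $O(e^{-\sigma x})$. In terms of $m_{KK}=\mu/U$ and the Hubble rate $H=1/t$, the error is

$$\exp\left(-\frac{\sigma}{\mu}\,\frac{m_{KK}}{H}\right),$$

and $\sigma/\mu$ may be taken as close to one as we like. The rest of the universe therefore affects a leg only nonperturbatively in $H/m_{KK}$.

To exhibit the static compactification, fix any size $R>0$ and put $t=t_0+T$, $x=(t_0/R)e^{Y/t_0}$. Then (3) becomes

$$ds^2=-dT^2+(1+T/t_0)^2\left(dY^2+R^2e^{-2Y/t_0}\gamma\right)+ds_m^2 .\tag{4}$$

For $|T|,|Y|\le\ell\ll t_0$ this differs from a product by $O(\ell/t_0)$. As $t_0\to\infty$ the exact solution thus converges, in $C^2$ on compact sets, to

$$\mathbb R^{1,m+1}\times(X,R^2\gamma).\tag{5}$$

The limit has exactly the prescribed moduli, and every size $R$ occurs.

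The curvature of (1) is $t^{-2}$ times the Weyl curvature of $g$. It is $O(U^{-2})$ in a leg and $O(t^{-2})$ in the adjoining junction. At fixed $t$, a non-flat leg reaches the string scale far enough down the cusp. In the metric (3), however, $U$ increases along every future-directed timelike curve. The stringy region is thus best regarded as part of the big bang, which, as in [1], we do not attempt to resolve.

### 2.3 Causal structure

Since $g$ is complete, the slices of constant $t$ are Cauchy surfaces. A light signal leaving $q_1\in M$ at time $t_1$ reaches $q_2$ at time $t_1e^{\mathrm{dist}(q_1,q_2)}$. Every event can therefore signal every comoving observer, in any leg.

A causal geodesic obeys $\dot t^2=p_0^2+p_1^2/t^2$ with constants $p_0,p_1$, and its speed in $M$ is $p_1/t^2$. Both $\dot t$ and this speed are bounded to the future, so the geodesic is future complete. A timelike geodesic has $p_0>0$ and covers a finite distance in $M$. The curvature along it therefore decays as $t^{-2}$.

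### 2.4 Spin structure and dynamical stability

The legs are joined along contractible necks. Any choice of orientations and spin structures on the $X_i$ therefore extends over $M$, and there is no selection rule.

The spin connection of (3) differs from that of the product only by terms containing Clifford multiplication by $dU$. If $X$ has parallel spinors, those supersymmetries of (5) that are annihilated by $dU$ survive in (3). Every leg of special holonomy is thus half-BPS up to the exponentially small error above, and the limit (5) has the full supersymmetry.

Manifolds with parallel spinors have $P\ge0$ [10], so part (d) applies to them. A transverse traceless perturbation $t^2h$ of the cone obeys [11]

$$(t\partial_t)^2h+d\,t\partial_th+L_gh=0 .$$

A spectral value $\lambda\ge1$ of $L_g$ gives $h\sim t^{-d/2\pm\sqrt{d^2/4-\lambda}}$, so all these modes decay.

### 2.5 Orientifolds

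The construction also applies when each $X_i$ is replaced by its quotient by a finite group of isometries (Appendix B.5). A reflection then produces a totally geodesic wall. For example, take $d=7$, $m=2$, and the list

$$X_{G_2},\qquad CY_3\times S^1,\qquad CY_3'\times S^1/\mathbb Z_2 ,$$

with arbitrary $G_2$ and Calabi–Yau manifolds. The legs are the bulk geometries of M-theory on $X_{G_2}$, type IIA on $CY_3$, and the $E_8\times E_8$ heterotic string on $CY_3'$ [12]. The gauge fields and curvature couplings on the walls enter at higher order in the gravitational coupling and are not included.

## 3 The landscape

### 3.1 Cobordisms and the extra end

Two manifolds can be the only ends of a connected space only if they are cobordant. The extra end in part (b) removes this restriction, because $X_1\sqcup X_2$ is always cobordant to $X_1\#X_2$. A K3 leg and a $T^4$ leg can be joined, for instance, although their signatures differ. The difference is carried by the region where all $d+1$ dimensions are large.

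### 3.2 All compactifications at once

There are countably many closed $d$-manifolds up to diffeomorphism, and the space of smooth metrics on each is separable. We can therefore choose a countable list that is dense among all closed connected Ricci-flat $d$-manifolds, and apply the theorem to it.

Given any Ricci-flat $(X,\gamma)$, take entries $\gamma_{i_j}\to\gamma$ of the list. In leg $i_j$, use the coordinates (4) with $R=1$ and $t_0$ sufficiently large. This proves the following.

> **Corollary.** For each $d$ and $m$ there is one globally hyperbolic, future geodesically complete vacuum spacetime of the form (1) whose late-time pointed $C^2$ limits include $\mathbb R^{1,m+1}\times(X,\gamma)$ for every closed connected Ricci-flat $d$-manifold $(X,\gamma)$.

For $(d,m)=(6,2)$ this is a ten-dimensional universe containing every Calabi–Yau threefold, at every smooth point of its moduli space, to any accuracy. For $(d,m)=(7,2)$ it is an eleven-dimensional universe containing every compact $G_2$ manifold in the same sense.

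## 4 Conclusions

Classical gravity with a uniform expansion connects all Ricci-flat compactifications of a given dimension, with no defects and no horizons.

Three limitations should be stated. First, the solutions solve the two-derivative equations exactly, but they are $\alpha'$-exact in the sense of [1] only in the flat case. A static Calabi–Yau compactification already receives corrections, and ours should be trusted where $U$ and $t$ are large in string units. Second, we have not decided whether the extra end can be removed when the legs are cobordant. Third, our stability statement concerns linear tensor modes only. It would be interesting to settle the last two questions, and to extend the construction to compactifications with flux.

## Appendix A: A single cusp

Throughout this appendix $d\ge4$ and $(X,\gamma)$ is fixed. Constants $C$ may depend on $X$ and on the fixed auxiliary choices.

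### A.1 The linearized equations

Let $\delta$ be minus the divergence, $\delta^*$ the symmetrized covariant derivative, and $(\mathring Ru)_{ab}=R_{acbd}u^{cd}$. Put $E(g)=\mathrm{Ric}_g+d\,g$ and $B_g=\delta+\frac12\nabla\,\mathrm{tr}$. We use the standard identities

$$B_gE(g)=0,\qquad 2B_g\delta_g^*=\nabla^*\nabla-\mathrm{Ric}_g ,\tag{A1}$$

and the Einstein operator in Bianchi gauge [13, 4],

$$\Phi_{\bar g}(u)=2E(\bar g+u)+2\delta^*_{\bar g+u}B_{\bar g}u .$$

Its linearization at $u=0$ is $\nabla^*\nabla u-2\mathring Ru+\mathrm{Ric}\circ u+u\circ\mathrm{Ric}+2d\,u$. This equals $L_{\bar g}u$ when $E(\bar g)=0$. We also use the conformal formula, for $g=x^{-2}\bar g$,

$$E(g)=\mathrm{Ric}_{\bar g}+x^{-1}\left[(d-1)\bar\nabla^2x+(\mathrm{tr}\bar\nabla^2x)\bar g\right]+d\left(1-|dx|^2_{\bar g}\right)g .\tag{A2}$$

On the cusp (2), write $L=L_{g_0}$, $D=x\partial_x$, $e^0=dx/x$, and

$$u=x^{-2}(a\,dx^2+2b\,dx+c)\equiv(a,b,c),\qquad |u|^2=a^2+2|b|^2+|c|^2 .$$

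Here $a,b,c$ are a function, a one-form and a symmetric tensor on $X$, all depending on $x$. In an orthonormal frame we have $\nabla_0u=Du$ and

$$\begin{aligned}(\nabla_ju)_{00}&=x\nabla_ja+2b_j,\\ (\nabla_ju)_{0k}&=x\nabla_jb_k+c_{jk}-a\gamma_{jk},\\ (\nabla_ju)_{kl}&=x\nabla_jc_{kl}-\gamma_{jk}b_l-\gamma_{jl}b_k,\\ \mathring Ru&=u-(\mathrm{tr}\,u)g_0+x^2(0,0,\mathring R_\gamma c).\end{aligned}\tag{A3}$$

Derivatives on the right are those of $\gamma$.

Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(X)$. The $L^2(g_0)$ product is then $(u,u')=\int\langle u,u'\rangle\,x^{-d-1}dx$. From (A3),

$$Q(u)\equiv(Lu,u)=\int\left(\|Du\|^2+T_x(u)-2\|u\|^2+2\|\mathrm{tr}\,u\|^2\right)x^{-d-1}dx ,\tag{A4}$$

where

$$T_x(u)=\|x\nabla a+2b\|^2+2\|x\nabla b+c-a\gamma\|^2+x^2\langle Pc,c\rangle+4x\langle\delta c,b\rangle+(2d+2)\|b\|^2 .$$

Let $\mathcal P(a,b,c)=(\nabla^*\nabla a,\nabla^*\nabla b,Pc)$. Expanding the squares gives

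$$\begin{aligned}T_x(u)-2\|u\|^2+2\|\mathrm{tr}\,u\|^2={}&x^2\langle\mathcal Pu,u\rangle+8x\langle\nabla a+\delta c,b\rangle\\&+2d\|a\|^2+2(d+1)\|b\|^2+2\|\mathrm{tr}\,c\|^2 .\end{aligned}\tag{A5}$$

Hence

$$Lu=(-D^2+dD+x^2\mathcal P)u+x\left(4\delta b,\ 2\nabla a+2\delta c,\ 4\delta^*b\right)+\left(2d\,a,\ (d+1)b,\ 2(\mathrm{tr}\,c)\gamma\right).\tag{A6}$$

### A.2 Light and heavy modes

On a Ricci-flat manifold, $\delta P=\nabla^*\nabla\,\delta$ and $\mathrm{tr}\,P=\nabla^*\nabla\,\mathrm{tr}$. Suppose $Pc=\lambda c$. If $\lambda<0$, these identities force $\delta c=0$ and $\mathrm{tr}\,c=0$. If $\lambda\ge0$, they give

$$\|\delta c\|^2=\langle c,\delta^*\delta c\rangle\le\|c\|\,\|\nabla\delta c\|=\sqrt\lambda\,\|c\|\,\|\delta c\| .$$

Divergences of eigentensors with distinct eigenvalues are orthogonal. So whenever $c$ is orthogonal to the negative eigenspaces of $P$,

$$\langle Pc,c\rangle\ge\|\delta c\|^2,\qquad T_x(u)\ge\|x\,\delta c+2b\|^2+(2d-2)\|b\|^2\ge0 .\tag{A7}$$

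Let $\mathcal K$ be the finite-dimensional sum of the eigenspaces of $\mathcal P$ with eigenvalue $\le0$. We call these the light modes. By the above, $\mathcal K$ is spanned by constant $a$, parallel $b$, the tensor $c=\gamma$, and a space $K$ of transverse traceless tensors. The space $K$ consists of the infinitesimal moduli and any tachyons.

By (A6), $L$ acts on each light mode as an ordinary differential operator

$$-D^2+dD+\lambda x^2+\Lambda .\tag{A8}$$

The pair $(\lambda,\Lambda)$ is $(0,2d)$ for the two scalar modes and $(0,d+1)$ for parallel $b$. For an eigentensor in $K$ we have $\lambda\le0$ and $\Lambda=0$. Since $L$ is symmetric, it commutes with the projection onto $\mathcal K$ at each $x$.

Call $u$ heavy if it is orthogonal to $\mathcal K$ at each $x$. For such $u$, (A7) bounds (A5) below by $-2\|u\|^2$. For $x\ge16/\mu$, (A5) is also at least

$$(x^2-16x/\mu)\langle\mathcal Pu,u\rangle\ge(\mu^2x^2-16\mu x)\|u\|^2 .$$

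Hardy's inequality reads $\int\|Du\|^2x^{-d-1}dx\ge\frac{d^2}4(u,u)$. Thus, for compactly supported heavy $u$,

$$Q(u)\ge(Wu,u),\qquad W(x)\ge\frac{d^2}4-2,\qquad \lim_{x\to\infty}\frac{W(x)}{x^2}=\mu^2 .\tag{A9}$$

If $P\ge0$, then (A7) always holds, and $Q(u)\ge(\frac{d^2}{4}-2)(u,u)$ for all compactly supported $u$. Strict positivity in that case is due to Kröncke [14].

### A.3 Solving the linear equation

Fix $0<\alpha<1$. We take local $C^{k,\alpha}$ norms of $(a,b,c)$ on balls of a fixed small radius in the metric $(1+x^{-2})(dx^2+\gamma)$. These are hyperbolic norms near $x=0$ and cylindrical norms at large $x$. Let $C^{k,\alpha}_\sigma$ be the Banach space of tensors whose local norms are $O(\min(x,1)e^{-\sigma x})$.

Fix $\sigma<\sigma'<\sigma''<\min(\mu,2\sigma)$. Mark two points of $X$, and choose three smooth cutoffs:

- $\eta(x)$ equals $1$ for $x\le\frac12$ and $0$ for $x\ge1$.
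- $\psi(x)\ge0$ is nonzero and supported in $(\frac12,1)$.
- $\zeta$ is a function on $X$, with values in $[0,1]$, that vanishes near the marked points. It equals $1$ outside discs so small that $\langle\zeta\kappa,\kappa\rangle$ is positive definite on $K$.

We identify $\kappa\in K$ with $(0,0,\kappa)$. Let $\Theta$ be the line of one-forms spanned by $\psi e^0$. Let $Z$ be the space of tensors $\psi\,[z_0g_0+(0,b,0)]$, with $z_0$ constant and $b$ parallel. Define

$$\mathcal X=C^{2,\alpha}_\sigma\oplus K\oplus\Theta\oplus Z,\qquad \mathcal Y=C^{0,\alpha}_{\sigma''}.$$

We will construct a bounded linear map $G:\mathcal Y\to\mathcal X$, $f\mapsto(v,\kappa,\theta,z)$, such that

$$L(v+\eta\zeta\kappa)+2\delta^*\theta+z=f .\tag{A10}$$

Here $\kappa$ changes the conformal boundary and $\theta$ changes the gauge. The term $z$ is an auxiliary source, which will vanish in the end. Boundary variations are used to remove a cokernel in [4], following Anderson, and finite-dimensional changes of gauge are used in [15]. Note that $L(\eta\zeta\kappa)\in\mathcal Y$ by (A6), because $\kappa$ is traceless.

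*Step 1: choosing $\kappa,\theta,z$.* Let $s_+\ge d$ and $s_-\le0$ be the roots of $-s^2+ds+\Lambda=0$. The operator (A8) has solutions $\phi_\pm\sim x^{s_\pm}$ as $x\to0$. They are pure powers if $\lambda=0$, and otherwise $x^{d/2}$ times Bessel functions of order $d/2$ in $\sqrt{-\lambda}\,x$. They grow at most polynomially at infinity, and

$$\phi_-D\phi_+-\phi_+D\phi_-=(s_+-s_-)x^d .$$

Let $\mathcal S$ be the span of the tensors $\phi_+k$, as $k$ runs over the light modes. Its dimension equals that of $K\oplus\Theta\oplus Z$. Its elements have convergent, bounded pairings with $\mathcal Y$.

Put $s=\frac12(d+\sqrt{d^2+8d})$ and $J=\mathrm{vol}(X)\int\psi\,x^{s-d-1}dx>0$. Let $k=(a,0,a'\gamma)$ with $a,a'$ constant. Using $\delta^*(\psi e^0)=(D\psi,0,-\psi\gamma)$, we find

$$\begin{aligned}\big(L(\eta\zeta\kappa),\phi_+\kappa'\big)&=-d\,\langle\zeta\kappa,\kappa'\rangle,\\ \big(\psi(0,b,0),\,x^{d+1}(0,b',0)\big)&=2\langle b,b'\rangle\textstyle\int\psi\,dx,\\ \big(\psi g_0,\,x^sk\big)&=(a+d\,a')J,\\ \big(\delta^*(\psi e^0),\,x^sk\big)&=-\big((s-d)a+d\,a'\big)J .\end{aligned}$$

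The first line is Green's formula for (A8), whose only boundary term is at $x=0$. All other pairings between the correction terms and $\mathcal S$ vanish. The last two lines are independent functionals of $(a,a')$, since $s>d+1$.

The pairing is therefore nondegenerate. There is a unique $(\kappa,\theta,z)$, bounded and linear in $f$, for which

$$f'=f-L(\eta\zeta\kappa)-2\delta^*\theta-z$$

is orthogonal to $\mathcal S$. It remains to solve $Lv=f'$. We treat the light and heavy parts separately, and normalize $\|f\|_{\mathcal Y}=1$.

*Step 2: light modes.* For each light component $f'_k$, take

$$v_k=\frac1{s_+-s_-}\left[\phi_-(x)\int_0^x\phi_+f'_k\,\frac{d\tau}{\tau^{d+1}}+\phi_+(x)\int_x^\infty\phi_-f'_k\,\frac{d\tau}{\tau^{d+1}}\right].$$

Both terms are $O(x)$ as $x\to0$, because $f'_k=O(x)$ and $s_-<1<s_+$. By Step 1 the first integral equals minus the integral from $x$ to $\infty$. Hence $v_k=O(e^{-\sigma'x})$ at infinity.

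*Step 3: heavy modes.* Let $f^\perp$ be the heavy part of $f'$. By (A9) and Gårding's inequality, $Lv_n=f^\perp$ has a unique heavy solution on $[1/n,n]\times X$ with zero boundary values.

We estimate it with an exponential weight, following Agmon [16]. Choose $\beta>\frac d2-1$ with $\beta^2<\frac{d^2}4-2$, which is possible because $d>3$. Let $F(x)$ be continuous, with

$$F=\beta\log x\quad(x\le1),\qquad F=0\quad(1\le x\le x_1),\qquad F=\sigma'(x-x_1)\quad(x\ge x_1).$$

Then $e^Ff^\perp$ is bounded in $L^2(g_0)$. For $x_1$ large, (A9) gives $W\ge(1+c_0)(DF)^2+c_0$ for some $c_0>0$. The identity

$$(Lv_n,e^{2F}v_n)=Q(e^Fv_n)-\big((DF)^2e^Fv_n,\,e^Fv_n\big)\tag{A11}$$

now bounds $e^Fv_n$ in $L^2(g_0)$, uniformly in $n$. Interior elliptic estimates then bound $v_n$ on compact sets.

Near $x=0$ we use a barrier, as in [17]. Choose $x_0$ so small that the last term of (A3) gives $2\,\mathring Ru\cdot u\le\frac52|u|^2$ for $x\le x_0$. Where $v_n\neq0$ in this region, Kato's inequality gives

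$$\nabla^*\nabla|v_n|\le|f^\perp|+\tfrac52|v_n| .$$

On the other hand $\nabla^*\nabla x=(d-1)x\ge3x$. At an interior positive maximum of $|v_n|/x$ we therefore have $|v_n|/x\le2\sup|f^\perp|/x$. Since $v_n$ vanishes at $x=1/n$ and is bounded at $x=x_0$, we obtain $|v_n|\le Cx$ on $[1/n,x_0]\times X$.

A subsequence converges to a heavy solution obeying both bounds. It is the only heavy solution with $e^Fv\in L^2(g_0)$. To see this, apply (A11) to a difference of two solutions, with $e^F$ multiplied by cutoffs $\chi(x)$ that tend to $1$ and have $|D\chi|$ bounded. The terms containing $D\chi$ tend to zero, so the difference vanishes. The solution is thus linear in $f$.

*Step 4: Hölder bounds.* The sum $v$ of the light and heavy solutions is $O(x)$ near $x=0$. Its cylindrical $L^2$ norm on a unit slab at large $x$ is $O(x^{(d+1)/2}e^{-\sigma'x})$. The operator $L$ is uniformly elliptic with bounded coefficients on hyperbolic balls in $x\le1$. The same holds for $x^{-2}L$ on cylindrical balls in $x\ge\frac12$. Schauder estimates give $\|v\|_{C^{2,\alpha}_\sigma}\le C$, which completes the construction of $G$.

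### A.4 The nonlinear equation

For $(v,\kappa,\theta,z)\in\mathcal X$ small, put $u=v+\eta\zeta\kappa$ and

$$\Psi=\Phi_{g_0}(u)+2\delta^*_{g_0+u}\theta+z .$$

The linear part of $\Psi$ is the left side of (A10). We claim that the remainder $\mathcal N$ is a smooth map into $\mathcal Y$ that vanishes to second order at the origin.

For $x\ge\frac12$, the tensor $x^{-2}\Psi$ is a smooth function of $u,\theta,z$ and their cylindrical derivatives, with uniformly bounded coefficients. So $\mathcal N=O(x^2e^{-2\sigma x})$, which suffices because $\sigma''<2\sigma$.

For $x\le\frac12$, write

$$\Psi=\Phi_{g_0}(\zeta\kappa)+\left[\Phi_{g_0}(\zeta\kappa+v)-\Phi_{g_0}(\zeta\kappa)\right].$$

The bracket is $O(x)$ and depends smoothly on $(v,\kappa)$, since $g_0$ has bounded geometry there. The components of the first term are smooth in $\kappa$ and smooth on $[0,\frac12]\times X$, and they vanish at $x=0$. Indeed $E(g_0+\zeta\kappa)=O(x^2)$ by (A2), while $B_{g_0}(\zeta\kappa)$ has components $x\,\delta(\zeta\kappa)$ because $\kappa$ is traceless. This proves the claim.

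Thus $f\mapsto\Psi(Gf)=f+\mathcal N(Gf)$ is a smooth map of a neighborhood of $0$ in $\mathcal Y$ into $\mathcal Y$, with derivative the identity at $0$. The inverse function theorem provides a map $S$ from a small ball in $\mathcal Y$ to $\mathcal X$ such that

$$\Psi(Sf)=f,\qquad S0=0,\qquad \|Sf-S\tilde f\|_{\mathcal X}\le C\|f-\tilde f\|_{\mathcal Y}.\tag{A12}$$

## Appendix B: Sewing the cusps together

Let $g_i$ be the metric (2) for $X_i$. We arrange the cusps in a chain, joining the second marked point of $X_i$ to the first marked point of $X_{i+1}$.

The order of choices matters. We first choose small radii $r_i\le1$ for the balls in (A12). We then choose, for each neck, a small parameter $\varepsilon$ that depends on the data of its two adjacent cusps. Constants in estimates on a neck may depend on those two cusps, but not on $\varepsilon$.

### B.1 The necks

Take normal coordinates $y$ at a marked point of $X_i$, and put $\rho^2=x^2+|y|^2$. Use primes for the corresponding quantities on cusp $i+1$. Let $M_i$ be cusp $i$ with the half-balls $\rho\le\varepsilon^{3/2}$ removed at its junctions. Following [4], identify the regions $\varepsilon^{3/2}<\rho,\rho'<\varepsilon^{1/2}$ by

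$$(x',y')=\frac{\varepsilon^2}{\rho^2}\,(x,Oy),\qquad O\in O(d).$$

The matrix $O$ can be chosen to match orientations. The identified region is the neck, and $M=\bigcup M_i$ has the topology stated in (b).

This inversion preserves the hyperbolic metric $g_H=x^{-2}(dx^2+dy^2)$. We have $g_i-g_H=O(\rho^2)$ and $g_{i+1}-g_H=O(\rho'^2)$, together with all $g_H$-covariant derivatives. So the two metrics agree to $O(\varepsilon)$ throughout the neck.

Let $\{\chi_i\}$ be a partition of unity on $M$. On a neck, $\chi_i$ is a fixed function of $\rho/\varepsilon$, equal to $0$ for $\rho\le\varepsilon/2$ and to $1$ for $\rho\ge2\varepsilon$. Set

$$g_*=\sum_i\chi_ig_i .$$

This metric is complete. Each $g_i$ is complete, and crossing a neck takes a distance of order $\log(1/\varepsilon)$.

If all the $X_i$ are flat, the metrics agree exactly on the necks. Then $g=g_*$ is hyperbolic and satisfies (a)–(c). Ricci-flat manifolds of dimension at most three are flat, so from now on we assume $d\ge4$.

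The error $E(g_*)$ is supported where $\varepsilon/2\le\rho\le2\varepsilon$. In the coordinates $(\tilde x,\tilde y)=(x,y)/\varepsilon$, we have there

$$\tilde x^2g_*=d\tilde x^2+d\tilde y^2+\varepsilon^2k ,$$

where $k$ is smooth up to $\tilde x=0$ with uniform bounds. Moreover $k(\partial_{\tilde x},\cdot)=0$ at $\tilde x=0$, because the inversion preserves the normal direction at the boundary. Formula (A2) then gives, in local Hölder norms,

$$E(g_*)=O(\varepsilon^2\tilde x)=O(\varepsilon x).\tag{B1}$$

### B.2 Matching the solutions

Let $\tilde\chi_i$ be a second cutoff supported in $M_i$. It equals $1$ except on the necks, where it is a fixed function of $\rho/\varepsilon^{3/2}$ that vanishes for $\rho\le\frac32\varepsilon^{3/2}$ and equals $1$ for $\rho\ge2\varepsilon^{3/2}$. Then $\tilde\chi_i\chi_i=\chi_i$. All these cutoffs have uniformly bounded $g_H$-derivatives.

Given $f=(f_i)$ with $\|f_i\|_{\mathcal Y_i}\le r_i$, let $S_if_i=(v_i,\kappa_i,\theta_i,z_i)$ and $u_i=v_i+\eta\zeta_i\kappa_i$. Put

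$$u=\sum_i\tilde\chi_iu_i,\qquad\theta=\sum_i\theta_i,\qquad z=\sum_iz_i,\qquad g=g_*+u ,$$

and define

$$\mathcal R(f)=\Phi_{g_*}(u)+2\delta_g^*\theta+z-\sum_i\tilde\chi_if_i .$$

By (A12), $\mathcal R$ vanishes outside the necks and near their edges. On a neck, the $\zeta_i$, $\theta$ and $z$ vanish, so

$$\mathcal R=\Phi_{g_*}(\tilde\chi_iv_i+\tilde\chi_{i+1}v_{i+1})-\tilde\chi_i\Phi_{g_i}(v_i)-\tilde\chi_{i+1}\Phi_{g_{i+1}}(v_{i+1}).$$

Let $w=x+x'$, so that $w\le2\varepsilon^{1/2}$ on the neck. We have $v_i=O(x)$ and $v_{i+1}=O(x')$. Expanding in the $v$'s gives four kinds of terms.

1. The constant term is $O(\varepsilon w)$, by (B1).
2. The linearizations at $g_*$, $g_i$ and $g_{i+1}$ have coefficients that differ by $O(\varepsilon)$. These differences contribute $O(\varepsilon w)$.
3. Derivatives of $\tilde\chi_i$ are supported where $\rho\le2\varepsilon^{3/2}$. There $x=\rho^2x'/\varepsilon^2\le4\varepsilon x'$, so they contribute $O(\varepsilon w)$. The same holds for $\tilde\chi_{i+1}$.
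4. The nonlinear terms are $O(w^2)=O(\varepsilon^{1/2}w)$.

These bounds hold in local $C^{0,\alpha}$ norms. The last three also hold for differences, with an extra factor $\|f_i-\tilde f_i\|+\|f_{i+1}-\tilde f_{i+1}\|$.

On the part of the neck where $\chi_i\ne0$ we have $w\le5x$. Each neck therefore contributes to $\chi_i\mathcal R$ an element of $\mathcal Y_i$ whose norm and Lipschitz constant are at most $C\varepsilon^{1/2}$.

Choose each $\varepsilon$ so that $C\varepsilon^{1/2}\le\frac18\min(r_i,r_{i+1})$. The map $f\mapsto(-\chi_i\mathcal R(f))_i$ then preserves the product of the closed balls. It is a contraction in the complete metric $\sup_i\|f_i-\tilde f_i\|/r_i$, for finite and infinite chains alike. At its fixed point $\sum\tilde\chi_if_i=-\mathcal R$, so

$$2E(g)+2\delta_g^*\omega+z=0,\qquad\omega\equiv B_{g_*}u+\theta .\tag{B2}$$

This is a quasilinear elliptic system for $u$ with smooth data, so $g$ is smooth.

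Let $\nu_i'>0$ be any prescribed numbers. By taking the $r_i$ and then the neck parameters small, we can arrange that $\theta_i$ and $z_i$ have norm at most $\nu_i'$, and that on all of $M_i$

$$\sum_{l=0}^2\left|\nabla^l(g-g_i)\right|_{g_i}\le\nu_i'(1+x)^2e^{-\sigma_ix}.\tag{B3}$$

In particular we can make $g$ uniformly equivalent to $g_*$, hence complete, and ensure $\mathrm{Ric}_g\le-g$.

For $x\ge1$ we have $g-g_i=v_i$, which gives (a). At the conformal boundary $v_i\to0$, and $\eta\zeta_i\kappa_i$ only changes the boundary metric. So $x^2g$ extends continuously to a metric there, as required in (b).

### B.3 The solution is Einstein

It remains to show that $\omega$ and $z$ vanish. Applying $B_g$ to (B2) and using (A1),

$$(\nabla^*\nabla-\mathrm{Ric}_g)\,\omega=-B_gz .\tag{B4}$$

Both $\omega$ and $\nabla\omega$ tend to zero at the conformal boundary and decay exponentially in each cusp. For an infinite chain, we take $\nu_i'\to0$ fast enough that $\sup_{M_i}|\omega|\to0$. Then $|\omega|$ attains its maximum. Since $\mathrm{Ric}_g\le-g$, evaluating (B4) at the maximum gives

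$$\sup|\omega|\le\sup|B_gz|\le\sup_iC_i\|z_i\| .\tag{B5}$$

For an estimate in the other direction, consider on cusp $i$ the one-forms

$$\xi=\xi_0\,x^se^0+x^{d+1}\,(b'/x),$$

with $\xi_0$ constant and $b'$ parallel. The operator $\nabla^*\nabla+d$ of $g_i$ acts on the two coefficient functions as $-D^2+dD+2d$ and $-D^2+dD+d+1$. It therefore annihilates $\xi$.

For $z_i=\psi[z_0g_i+(0,b,0)]$, formula (A3) gives

$$B_{g_i}z_i=\tfrac{d-1}2z_0(D\psi)\,e^0-\big((D-d-1)\psi\big)\,(b/x),$$

and so

$$(B_{g_i}z_i,\xi)=-\tfrac{d-1}2(s-d)J\,z_0\xi_0+(d+2)\langle b,b'\rangle\int\psi\,dx .$$

This pairing is nondegenerate, and it remains so when $g_i$ is replaced by the nearby metric $g$.

Now pair (B4) with $\chi_i\xi$ and integrate by parts. There is no boundary term in the cusp, where $\omega$ decays exponentially. There is none at the conformal boundary, where $\xi$ and $\nabla\xi$ are $O(x^{d+1})$ and the area grows as $x^{-d}$. For a suitable $\xi$ with coefficients of unit size, we obtain

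$$\|z_i\|\le C_i'\,\sup|\omega|\int_M\left|(\nabla^*\nabla-\mathrm{Ric}_g)(\chi_i\xi)\right|dv_g .$$

Derivatives of $\chi_i$ contribute $O(\varepsilon^{d+1})$ to the integral. The difference between $g$ and $g_i$ contributes $O(\nu_i')$ by (B3). Here we use that $|\xi|\,x^{-d-1}$ is bounded near $x=0$ and grows only polynomially at infinity.

Taking these parameters small, we get $C_i\|z_i\|\le\frac12\sup|\omega|$ for every $i$. With (B5) this forces $\omega=0$ and $z=0$. Equation (B2) then reads $\mathrm{Ric}_g=-d\,g$.

### B.4 Stability

Assume $P_i\ge0$ for all $i$, and let $Q_i$ and $Q_g$ be the quadratic forms of $L_{g_i}$ and $L_g$. By Appendix A.2, we have $T_x\ge0$ and $Q_i(h)\ge2(h,h)$.

Let $h$ have compact support in $M_i$. The curvature of $g_i$ is $O((1+x)^2)$, so (B3) implies

$$|Q_g(h)-Q_i(h)|\le C\nu_i'\int\left((1+x)^{-2}|\nabla h|^2+|h|^2\right)dv_{g_i}.$$

On each slice, (A3) gives $\int_X|\nabla h|^2\le\|Dh\|^2+T_x(h)+Cx^2\|h\|^2$. By (A4), the integral over $x$ of the nonnegative quantity $\|Dh\|^2+T_x(h)$ is at most $Q_i(h)+2(h,h)$. Hence

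$$|Q_g(h)-Q_i(h)|\le C\nu_i'\,Q_i(h).$$

For small $\nu_i'$ it follows that $Q_g(h)\ge\frac32\int|h|^2dv_g$.

Finally, choose functions $\vartheta_i$ supported in $M_i$, with $\sum\vartheta_i^2=1$, that depend on each neck only on $\log\rho/\log\varepsilon$. Their gradients are $O(1/|\log\varepsilon|)$. For any compactly supported $h$ and sufficiently small necks,

$$Q_g(h)=\sum_iQ_g(\vartheta_ih)-\int\sum_i|\nabla\vartheta_i|^2|h|^2dv_g\ \ge\ \int|h|^2dv_g .$$

This proves (d) and completes the proof of the theorem.

### B.5 Quotients

Let a finite group $\Gamma_i$ act effectively by isometries on $X_i$. Choose the marked points on distinct free orbits, and take $\zeta_i$ invariant and vanishing near both orbits. Each step in Appendix A.3 produces a uniquely specified solution, so $G$ and $S$ preserve $\Gamma_i$-invariant data. They therefore descend to the quotient cusp. The necks avoid the fixed loci, and in Appendix B.3 the one-form $\xi$ can be taken invariant. The argument above thus applies unchanged, and gives an Einstein orbifold with cusps over the $X_i/\Gamma_i$.
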